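\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Cat}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\TT}{\mathcal T}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}

\begin{document}

\title[A continuum of Type-II rates for closed hypersurfaces]{Mean curvature flow of closed hypersurfaces with a continuum of Type-II blow-up rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Mean curvature flow; closed hypersurfaces; Type-II blow-up rates; catenoid; gluing.}
\subjclass[2020]{53E10 (primary), 35B44, 35K59 (secondary)}

\begin{abstract}
We show that the Type-II blow-up rates of closed immersed hypersurfaces moving by mean curvature are not quantized. For every $n\ge3$ and every real number $\beta>(n-1)/(n-2)$, we construct a mean curvature flow of immersed $n$-spheres in $\R^{n+1}$ that behaves as follows near its first singular time $T$: (1) The maximum of the curvature is asymptotic to a constant multiple of $(T-t)^{-\beta}$. (2) At the scale of the highest curvature, the solution converges to a catenoid. (3) The tangent flow is a hyperplane of multiplicity four, whatever the value of $\beta$. The exponent is a ratio of curvatures of the final time slice. In particular, every rate that Isenberg and Wu obtained for noncompact hypersurfaces is attained by closed hypersurfaces in all sufficiently high dimensions.
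\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A family of immersions $\varphi(t):M^n\to\R^{n+1}$, with images $M_t$, is a mean curvature flow (MCF) if
\begin{equation}\label{eq:mcf}
\p_t\varphi=\vec H .
\end{equation}
When $M$ is closed, the flow exists up to a finite time $T$, at which the second fundamental form $A$ becomes unbounded \cite{Hui84}. The singularity is of \emph{Type I} if $(T-t)^{1/2}\max|A|$ stays bounded, and of \emph{Type II} otherwise. Type-I singularities are modeled on self-shrinking solutions \cite{Hui90}. For Type-II singularities, scaling does not predict the rate of blow-up, and a basic question is which rates can occur.

For closed hypersurfaces, the known rates come in discrete families. The degenerate neckpinches of Angenent and Vel\'azquez \cite{AV97} blow up like $(T-t)^{-1+1/m}$ with an integer $m\ge3$. Vel\'azquez \cite{Vel94} found another sequence of rates at the Simons cone. His solutions were analyzed further in \cite{GS,Sto}, made compact by Liu \cite{Liu}, and extended to other minimizing cones by Huang \cite{Hua}. In each case the exponent is computed from an eigenvalue of the linearization at the tangent flow. There is also a rigidity theorem. For closed embedded mean convex flows, Fang, Han and Wang \cite[Theorem 1.1]{FHW} prove that the best exponent $\theta$ in the bound $H\le C|T-t|^{-\theta}$ near an isolated degenerate neck is always one of the numbers $1-1/m$.

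Noncompact hypersurfaces behave differently. For every real $\gamma>1/2$, Isenberg and Wu \cite{IW} constructed complete convex solutions whose curvature blows up like $(T-t)^{-(\gamma+1/2)}$. The case $\gamma=1/2$ was added in \cite{IWZ}. In these examples the singularity forms at spatial infinity, and $\gamma$ is prescribed by the rate at which the initial hypersurface approaches a cylinder there. Both papers stress the contrast between this continuum and the ``quantized'' rates of the compact examples. It is natural to suspect that compactness forces quantization, since a closed hypersurface has no end on which to prescribe an exponent and becomes real analytic at once. In this paper we show that, for immersed hypersurfaces, it does not.

To state the result, we write points of $\R^{n+1}$ as $(x,z)$ with $x\in\R^n$. For $n\ge3$ the catenoid lies between two parallel hyperplanes. We let $\Cat$ be the catenoid about the $z$-axis whose ends are asymptotic to $z=\pm1$. Its waist has radius
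\[
b=\Big(\int_1^\infty(\xi^{2n-2}-1)^{-1/2}\,d\xi\Big)^{-1}.
\]
We let $\Cat'$ be the congruent catenoid about the $x_1$-axis, also centered at the origin.

\begin{thm}\label{thm:main}
For any integer $n\ge3$ and any real number $\beta>\frac{n-1}{n-2}$, there is a smooth MCF of immersions $\varphi(t):S^n\to\R^{n+1}$, $0\le t<T$, which becomes singular only at the origin and has the following properties as $t\nearrow T$.
\begin{enumerate}
\item The curvature blows up at the exact rate
\[
\lim_{t\nearrow T}\,(T-t)^{\beta}\max_{M_t}|A|=\frac{\sqrt{n(n-1)}}{b}.
\]
\item There are points $\xi(t)=(b+o(1))(T-t)e_1$ such that $(T-t)^{-\beta}(M_t-\xi(t))$ converges locally smoothly to $\Cat'$.
\item The dilations $(T-t)^{-1}M_t$ converge to $\Cat$ with multiplicity two, smoothly away from $be_1$. The dilations $(T-t)^{-1/2}M_t$ converge to $\{z=0\}$ with multiplicity four, smoothly away from the origin.
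\item Near the origin, the limit $M_T$ consists of four graphs of the form $z=\pm\frac12\sum k_ix_i^2+o(|x|^2)$, and
\begin{equation}\label{eq:beta}
\beta=-\frac{nk_1}{k_1+\dots+k_n}.
\end{equation}
\end{enumerate}
\end{thm}

Thus a continuum of rates occurs with one topological type, one tangent flow and one Type-II model. In $\R^4$ every exponent $\beta>2$ occurs. The rate $(T-t)^{-(\gamma+1/2)}$ of \cite{IW} occurs for a closed hypersurface as soon as $n>2+2/(2\gamma-1)$. By restarting the flow at a positive time, we may take the initial hypersurface to be real analytic. This distinguishes our solutions from the wave maps of Krieger, Schlag and Tataru \cite{KST}, whose continuum of rates is tied to limited regularity.

The hypersurfaces we construct have self-intersections. This is to be expected of a tangent flow of higher multiplicity, in view of the multiplicity one conjecture, proved for surfaces in \cite{BK}. We do not decide whether closed \emph{embedded} hypersurfaces admit a continuum of rates. Nor do we treat $n=2$ or the exponents $\beta\le\frac{n-1}{n-2}$.

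The mechanism is as follows. We take a smooth flow and its mirror image, arranged to be tangent at a saddle point at time $T$, and join them by a catenoidal neck of size $T-t$. Such a neck can slide, and it moves with velocity $-n\nabla\log w$, where $w$ is the separation of the two sheets. A small displacement in the $x_1$-direction therefore decays like $(T-t)^\beta$, with $\beta$ given by \eqref{eq:beta}. This exponent is not yet visible in the curvature. To make it visible, we take two copies of the flow with opposite displacements. Their necks are at distance of order $(T-t)^\beta$ from each other, and we join them by a further catenoid of that size.

The proof is a gluing construction, and its general tools are well established. Catenoidal bridges and the forces on them are central to the doubling of minimal surfaces \cite{KY}. Weighted estimates on higher-dimensional catenoids appear in \cite{FP}. For parabolic gluing with modulation parameters, see \cite{BrK,DPW}, and see \cite{STW}, where linear estimates for Lagrangian MCF are deduced from Liouville theorems. Flows in which two sheets joined by a neck merge in infinite time were found by Chen and Sun \cite{CS}. The new point here is the use of the sliding of one neck to set the size of another.

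In Section \ref{sec:formal} we describe the building blocks and derive \eqref{eq:beta} formally. Section \ref{sec:linear} treats the linearized equation in the interior and exterior regions. In Section \ref{sec:one} we patch the regions together, construct a flow with one neck, and study its displacement. In Section \ref{sec:two} we join two displaced copies of that flow. Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main}.

\section{Matched asymptotics and the formal solution}\label{sec:formal}

From now on $n$ and $\beta$ are fixed as in Theorem \ref{thm:main}. We put the singular time at $t=0$ and write $s=-t$. A dot denotes $d/dt$. We let $G$ be the group generated by the reflections in the $n+1$ coordinate hyperplanes, and $G'$ the subgroup that fixes $e_1$. We fix a smooth cutoff $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and we set $R=2b$.

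\subsection{The catenoid}

For $p=(p',p_{n+1})\in\Cat$, write $\bar r=|p'|$. Then $\Cat$ is given by $p_{n+1}=\pm\psi(\bar r)$, where
\[
\psi(\bar r)=\int_b^{\bar r}\big((\xi/b)^{2n-2}-1\big)^{-1/2}d\xi .
\]
Near infinity, $1-\psi$ is $\bar r^{\,2-n}$ times a smooth function of $1/\bar r$. We have $|A|^2=n(n-1)b^{2n-2}\bar r^{-2n}$, so $\max|A|=\sqrt{n(n-1)}/b$. We choose the unit normal $\nu$ that tends to $\pm e_{n+1}$ on the end asymptotic to $z=\pm1$, and define
\[
J=\Delta+|A|^2,\qquad Z=\nu\cdot e_1=-b^{n-1}p_1\bar r^{-n},\qquad
\Phi=p_1\,(p\cdot\nu)-\tfrac12|p|^2Z .
\]
A smooth function on $\Cat$ is called \emph{regular} if on each end it is a smooth function of $(1/\bar r,\,p'/\bar r)$ up to $1/\bar r=0$. Regular functions are bounded.

\begin{lemma}\label{lem:cat}
\textup{(a)} We have $J\Phi=-nZ$. The functions $\Phi-p_1$ and $p^T\cdot\nabla\Phi-\Phi$ are regular, where $p^T$ is the tangential part of $p$.

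\textup{(b)} Let $Jv=0$, with $v$ even in $p_2,\dots,p_n$. If $v$ is even in $p_1$ and tends to zero at infinity, then $v=0$. If $v$ is odd in $p_1$ and $v=o(\bar r)$, then $v\in\R Z$. With $\Delta$ in place of $J$, we have $v=0$ in both cases.
\end{lemma}

\begin{proof}
(a) Put $S=p\cdot\nu$. On a minimal hypersurface, $JS=JZ=0$, $\Delta p_1=0$ and $\Delta|p|^2=2n$. Hence
\[
J\Phi=2e_1^T\cdot\nabla S-2p^T\cdot\nabla Z-nZ .
\]
The first two terms cancel because the Weingarten map is symmetric. The functions $\bar r^{\,n-2}(S-1)$ and $\bar r^{\,n-1}Z$ are regular, and $p^T\cdot\nabla p_1=p_1-SZ$. Since $n\ge3$, the remaining claims follow.

(b) Expand $v$ in spherical harmonics in $p'/\bar r$. On each end, the ODE for a component of degree $j$ has solutions asymptotic to $\bar r^{\,j}$ and to $\bar r^{\,2-n-j}$. In degree zero, the solutions are spanned by $S$ and $\nu\cdot e_{n+1}$. Their limits on the two ends are $(1,1)$ and $(1,-1)$, so no nonzero combination decays.

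In degree $j\ge1$, a solution that is $o(\bar r)$ must decay like $\bar r^{\,2-n-j}$ on both ends. For $j=1$ it is then a multiple of the positive solution $\bar r^{\,1-n}$ given by translations. For $j\ge2$ its quotient by $\bar r^{\,1-n}$ tends to zero on both ends, and so vanishes by the maximum principle. The parity assumptions now give the claims for $J$. For $\Delta$, every component decays and therefore vanishes.
\end{proof}

\subsection{The background flow}

\begin{lemma}\label{lem:sigma}
There is a smooth MCF of embedded spheres $\Sigma_t$, $-t_*\le t\le0$, invariant under the reflections in $x_1,\dots,x_n$, which near the origin is a graph $z=h(x,t)$ with
\[
\Big|h(x,t)-s-\tfrac12\sum k_ix_i^2\Big|\le C(s+|x|^2)^2,\qquad k_1=\beta/n,\qquad \sum k_i=-1 .
\]
\end{lemma}

\begin{proof}
Choose a smooth family of embedded spheres with these symmetries, indexed by $\lambda\in[0,2\beta/n]$, which near the origin agree with the graphs of $\frac12(\lambda x_1^2-(1+\lambda)x_2^2)$. Evolve them for a short common time. At $x=0$, each resulting graph has zero gradient and a diagonal Hessian $(k_i)$ with negative trace. The ratio $-k_1/\sum k_i$ is continuous in $\lambda$ and close to $\lambda$, so it equals $\beta/n$ for some $\lambda$. Translate this point to the origin of spacetime and dilate so that $\sum k_i=-1$. The graphical MCF equation gives $h_t(0,0)=-1$, and the estimate is Taylor's formula.
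\end{proof}

We fix $r_0>0$ such that $h$ is defined for $|x|\le 8r_0$.

\subsection{Matching}

This subsection is formal and serves only as motivation. Near the origin, $\Sigma_t$ and its mirror image in $\{z=0\}$ lie at heights close to $\pm s$, so they match the ends of $s\Cat$. Now center the neck at $a(t)e_1$, with $|a|\ll s$. With $x_1$ measured from the new center, the sheets have heights close to $\pm(s+k_1ax_1)$. Since $\Phi-p_1$ is bounded, this tilt is matched by the normal graph of $k_1as\Phi$ over the neck. By Lemma \ref{lem:cat}, that graph has normal velocity $s^{-2}J(k_1as\Phi)=-nk_1aZ/s$. Translation of the neck has normal velocity $\dot aZ$. Equating the two gives
\begin{equation}\label{eq:formal}
\dot a+\frac{\beta}{s}\,a=0,\qquad\text{with solution}\qquad \alpha(t):=s^\beta .
\end{equation}

Consider the two flows with displacements $\pm\alpha$. Near the point $sbe_1$ of the waist, they look like parallel hyperplanes at distance $2\alpha$, and so they match the ends of $\alpha\Cat'$. The small neck pulls on each large neck with a force of order $\alpha^{n-1}$. The drag on a large neck is of order $s^n|\dot\alpha|$. Thus \eqref{eq:formal} should persist if $\alpha^{n-2}\ll s^{n-1}$, which is our hypothesis on $\beta$.

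\section{The linearized equation}\label{sec:linear}

We fix $\delta\in(0,1/20)$ such that
\begin{equation}\label{eq:delta}
3\delta<2(\beta-1),\qquad \tfrac{n+1}{2}\delta<(n-2)(\beta-1)-1,\qquad 2\beta+3\delta\notin\mathbb Z .
\end{equation}
We work on time intervals $I=[-t_0,0)$. Constants $C$ do not depend on $t_0$, and $o(1)$ refers to $t_0\to0$. We use the standard parabolic Schauder and regularity theory \cite{LSU}.

\subsection{Local norms}

A \emph{family} is a map $F:\M\to\R^{n+1}$ on a spacetime $\M\cong M\times I$ that is an immersion on each time slice, together with a unit normal $\nu$. Its \emph{error} is
\[
E(F)=(\p_tF-\Delta F)\cdot\nu .
\]
The error does not depend on the parametrization, and it vanishes exactly when $F$ is a reparametrized MCF. For $V:\M\to\R^{n+1}$ we write
\[
E(F+V)=E(F)+L_FV+Q_F(V),
\]
where $L_F$ is the linearization of $E$ at $F$. Let $P_F=\p_t^\perp-\Delta-|A|^2$, where $\p_t^\perp$ is the time derivative along normal trajectories. The first variation formulas give $L_F(u\nu)=P_Fu$. Tangential fields generate reparametrizations, and translations do not change $E$. Hence
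\begin{equation}\label{eq:exact}
L_FV=P_F(V\cdot\nu)\quad\text{and}\quad P_F(\nu\cdot e_1)=0\qquad\text{if } E(F)=0 .
\end{equation}

A positive function $\ell$ on $\M$ is a \emph{scale} for $F$ if the following holds with uniform constants. Each point is the center of a chart, with $t$ as last coordinate, whose domain is a two-sided parabolic cylinder of radius a small fixed multiple of $\ell$, restricted to $t\in I$. After parabolic rescaling by the value of $1/\ell$ at the center, the function $\ell$ and the induced metric are bounded above and below, and $\nu$ and a translate of $F$ are bounded in $C^{2+\delta,1+\delta/2}$.

We denote by $|u|_0$ and $|u|_2$ the $C^{\delta,\delta/2}$ and $C^{2+\delta,1+\delta/2}$ norms of $u$ as a function of the rescaled coordinates. They are functions of the center of the chart. For smooth $u$, we write $u=O(w)$ if $u$ and each of its rescaled derivatives is bounded by a multiple of $w$. For vector fields we put
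\begin{gather*}
\langle V\rangle=|\nabla V|_0,\qquad [V]=|\nabla V|_0+\ell|\nabla^2V|_0+\ell|\p_tV|_0,\\
\{V,U\}=[V]\langle U\rangle+\langle V\rangle[U].
\end{gather*}
These quantities involve only derivatives, so they do not see constant translations. Passing to a smaller scale increases none of our local norms by more than a constant factor.

\begin{lemma}\label{lem:pert}
Let $\ell$ be a scale for $F$. Wherever $[V],[V']$ are bounded and $\langle V\rangle,\langle V'\rangle$ are sufficiently small,
\begin{align}
\ell|E(F+V)-E(F)|_0&\le C[V],\qquad \ell|L_FU|_0\le C[U],\label{eq:p1}\\
\ell|(L_{F+V}-L_F)U|_0&\le C\{V,U\},\label{eq:p2}\\
\ell^2|(P_{F+V}-P_F)u|_0&\le C[V]\,|u|_2,\label{eq:p3}\\
\ell|Q_F(V)-Q_F(V')|_0&\le C\{V,V-V'\}+C\{V',V-V'\}.\label{eq:p4}
\end{align}
Smallness is not needed in \eqref{eq:p1}--\eqref{eq:p3} if $\ell$ is also a scale for $F+V$, with the same charts.
\end{lemma}

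\begin{proof}
Rescale so that $\ell=1$, and put $Y=\p_tF-g^{ij}\p_i\p_jF$. Then
\[
E(F)=Y\cdot\nu,\qquad P_Fu=\p_tu-g^{ij}\p_i\p_ju-g^{ij}(Y\cdot\p_iF)\p_ju-|A|^2u .
\]
Here $g^{ij}$ and $\nu$ are smooth functions of $\nabla F$. So $E$ is linear in $(\p_tF,\nabla^2F)$ with coefficients smooth in $\nabla F$, and the coefficients of $P_F$ are smooth in $(\nabla F,\nabla^2F,\p_tF)$. The mean value theorem gives \eqref{eq:p1}--\eqref{eq:p3}. Integrating \eqref{eq:p2} along the segment from $V'$ to $V$ gives \eqref{eq:p4}. Where $\langle V\rangle$ is bounded below, the last assertion follows by estimating the terms separately.
\end{proof}

\subsection{Interior region}

On the static catenoid $\Cat\times\R$, with time $\tau$ and scale $\bar r$, let $X_\theta$ and $Y_\theta$ be the spaces with norms $\sup\bar r^{-\theta}|U|_2$ and $\sup\bar r^{\,2-\theta}|f|_0$. Define
\[
\Lambda(U)(\tau)=\int_{\Cat}\chi(\bar r/R)\,Z\,U(\cdot,\tau),\qquad \TT U=\p_\tau U-JU+\Lambda(U)Z .
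\]
Note that $\Lambda(Z)>0$, and that $\Lambda$ vanishes on functions that are even in $p_1$.

\begin{lemma}\label{lem:interior}
The operator $\TT:X_\theta\to Y_\theta$ is an isomorphism
\begin{enumerate}
\item[(i)] on functions even in $p_1,\dots,p_n$, if $2-n<\theta<0$;
\item[(ii)] on functions odd in $p_1$ and even in $p_2,\dots,p_n$, if $\theta=1-\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: $\TT$ is injective.} Suppose $\TT U=0$, and put $v=U+(\int_0^\tau\Lambda(U))Z$. Then $\p_\tau v=Jv$ and $|\p_\tau v|\le C\bar r^{\,\theta-2}$. Interior estimates give $|\p_\tau^jv|_2\le C_j\bar r^{\,\theta-2j}$ for $j\ge1$. For large $j$, the function $\p_\tau^jv$ is therefore a solution in $L^2(\Cat)$ that is bounded for all $\tau\in\R$.

The operator $J$ is self-adjoint and bounded above. By the spectral theorem, the positive spectral part of such a solution would grow as $\tau\to\infty$, and the negative part would grow as $\tau\to-\infty$. So $\p_\tau^jv$ lies in $\ker J$ and is constant in time. Hence $v$ is a polynomial in $\tau$. Since $\p_\tau v$ is bounded, $v=v_0+\tau v_1$, with $Jv_1=0$, $Jv_0=v_1$ and $v_0=U(\cdot,0)$.

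In case (i), $v=U$ is bounded, so $v_1=0$, and $v_0=0$ by Lemma \ref{lem:cat}. In case (ii), that lemma gives $v_1=\lambda Z$. Green's formula yields
\[
\lambda\int_\Cat Z^2=\lim_{L\to\infty}\int_{\{\bar r=L\}}(Z\,\p_{\mathbf n}v_0-v_0\,\p_{\mathbf n}Z)=0,
\]
because the boundary integral is at most $CL^{\theta-1}$. So $v_1=0$ and $v_0\in\R Z$. It follows that $U=e(\tau)Z$ with $e'+\Lambda(Z)e=0$. As $e$ is bounded on $\R$, it vanishes.

\emph{Step 2: $\TT_0=\p_\tau-\Delta$ is an isomorphism.} The argument of Step 1, with $v=U$, shows that an element of its kernel is static and harmonic. It is then zero by Lemma \ref{lem:cat}.

For surjectivity we use barriers. Minimality gives
\[
-\Delta|p|^{-\gamma}\ge\gamma(n-2-\gamma)|p|^{-\gamma-2}\qquad(0<\gamma<n-2).
\]
In case (i), take $\Theta=|p|^\theta$. In case (ii), work on $\{p_1>0\}$ and take $\Theta=p_1^\theta+|p|^{-1/2}$, noting that $-\Delta p_1^\theta=\theta(1-\theta)p_1^{\theta-2}(1-Z^2)$. In both cases $0<\Theta\le C\bar r^{\,\theta}$ and $-\Delta\Theta\ge C^{-1}\bar r^{\,\theta-2}$. Solve $\TT_0U=f$ on $\{\bar r\le L\}\times[-L,\infty)$ with zero initial and boundary values. The solution has the parities of $f$, and $|U|\le C\|f\|\Theta$ by the maximum principle. Letting $L\to\infty$ and using interior estimates, we obtain a solution in $X_\theta$.

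\emph{Step 3: an a priori estimate.} Write $\TT=\TT_0+B$. In case (ii), $\Lambda(U)$ is bounded in $C^1(\R)$, so $|\Lambda(U)Z|_0\le C\bar r^{\,\delta+1-n}\|U\|$. In both cases it follows that
\begin{equation}\label{eq:B}
\bar r^{\,2-\theta}|BU|_0\le C\bar r^{-1/2}\|U\| .
\end{equation}
Suppose that $\|U_j\|=1$ and $\|\TT U_j\|\to0$. By Step 2, $\|BU_j\|$ is bounded below. By \eqref{eq:B}, this norm is nearly attained over a fixed compact subset of $\Cat$, and after time translations it is nearly attained at $\tau=0$. A subsequence then converges locally to some $U\in X_\theta$ with $\TT U=0$ and $BU\ne0$. This contradicts Step 1. Hence $\|U\|\le C\|\TT U\|$.

\emph{Step 4: $\TT$ is surjective.} On functions with a given period in $\tau$, the operator $\TT_0$ is an isomorphism, and $B$ is compact by \eqref{eq:B}. There $\TT$ is injective and of index zero, hence surjective. Given $f\in Y_\theta$, extend its restriction to $|\tau|\le L$ periodically by repeated reflection in $\tau$, and solve the periodic problem. Step 3 bounds the solutions independently of $L$, and we let $L\to\infty$.
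\end{proof}

\subsection{Exterior region}

On $\R^n\times I$ we use the scale $\rho=(s+|x|^2)^{1/2}$. The next lemma rests on the classical device of subtracting a Taylor polynomial from the heat kernel; compare \cite{AlV}.

\begin{lemma}\label{lem:exterior}
Let $m>0$ not be an integer. There is a linear map $f\mapsto v$, commuting with reflections, such that $(\p_t-\Delta)v=f$ and
\[
\sup\rho^{-m}|v|_2\le C\sup\rho^{2-m}|f|_0 .
\]
\end{lemma}

\begin{proof}
Normalize the right-hand supremum to be $1$. Extend $f$ to $t<-t_0$ by keeping $\rho^{2-m}f$ constant in time. Let $\Gamma$ be the heat kernel, extended by zero to negative times, and let $N=\lfloor m\rfloor$. For spacetime points $\mathbf x$ and $\mathbf y\ne0$, let $\Gamma_N(\mathbf x;\mathbf y)$ be the Taylor polynomial of $\mathbf x\mapsto\Gamma(\mathbf x-\mathbf y)$ at $0$ of parabolic degree $N$. It solves the heat equation in $\mathbf x$. Put
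\[
v(\mathbf x)=\int_{\{t<0\}}\big(\Gamma(\mathbf x-\mathbf y)-\Gamma_N(\mathbf x;\mathbf y)\big)f(\mathbf y)\,d\mathbf y .
\]
Where $\rho(\mathbf y)\ge4\rho(\mathbf x)$, the kernel is at most $C\rho(\mathbf x)^{N+1}\rho(\mathbf y)^{-n-N-1}$. Elsewhere we estimate its two terms separately, using
\[
|\Gamma_N|\le C\sum_{j\le N}\rho(\mathbf x)^j\rho(\mathbf y)^{-n-j}.
\]
Spacetime has parabolic dimension $n+2$, and $N<m<N+1$. So all the integrals converge, and $|v|\le C\rho^m$ by scaling. Interior Schauder estimates complete the proof.
\end{proof}

\section{A flow with one neck}\label{sec:one}

\subsection{The approximate solution}

Let $F_\Cat(p,t)=sp$ be the shrinking catenoid. On it we write $x=sp'$ and $r=|x|=s\bar r$. In the coordinates $(p,t)$,
\begin{equation}\label{eq:Pcat}
P_{F_\Cat}=\p_t+s^{-1}p^T\cdot\nabla-s^{-2}J .
\end{equation}
Choose a smooth rotationally symmetric function $\varsigma$ on $\Cat$ that is odd in $p_{n+1}$ and equals $\operatorname{sign}p_{n+1}$ for $\bar r\ge R$. For $r\le4r_0$ define
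\[
\tilde F=F_\Cat+(h(x,t)-s)\,\varsigma(p)\,e_{n+1}.
\]
For $Rs\le r\le4r_0$ this parametrizes the two graphs
\begin{equation}\label{eq:graphs}
z=\pm\big[h(x,t)-\chi(r/4r_0)\,s\,(1-\psi(r/s))\big].
\end{equation}
We use \eqref{eq:graphs} up to $r=8r_0$, and continue with $\Sigma_t$ and its mirror image. The result is a $G$-equivariant family $\tilde F:\M\to\R^{n+1}$ of immersed spheres.

Extend $r$ to the rest of $\M$ as a $G$-invariant function that is at least $8r_0$ there and is smooth up to $t=0$. Then $r$ is a scale for $\tilde F$. We use the coordinates $(p,t)$ for $r\le2Rs$ and $(x,t)$ on the graphs. Put
\[
\rho=(s+r^2)^{1/2},\qquad q=r/\rho^2 .
\]
The function $q$ is comparable to $\bar r$ for $r\le\sqrt s$, and to $1/r$ for $r\ge\sqrt s$. We will often use the inequalities
\begin{equation}\label{eq:q}
C^{-1}\le q\le\rho^{-1},\qquad rq\le1 .
\end{equation}

We have $s=O(\rho^2)$ and $1/\bar r=O(q^{-1})$. Hence regular functions on $\Cat$ are $O(1)$, and $Z=O(q^{-2})$. For $r\le4r_0$ we have $\tilde F-F_\Cat=O(r^2)$ and $E(F_\Cat)=-p\cdot\nu=O(1)$. The graphs \eqref{eq:graphs} differ from exact solutions by $O(\rho^2q^{-1})=O(rq^{-2})$. Applying \eqref{eq:p1} to both descriptions, and using $r=\rho^2q$, we obtain
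\begin{equation}\label{eq:err1}
r|E(\tilde F)|_0\le C\min\{\rho^2q,\;q^{-2}\}\le C\rho^{1/3}q^{-3/2}.
\end{equation}

\subsection{Patching the regions}

All functions on $\M$ will be $G'$-invariant. We split them as $u=u^\ev+u^\od$ under the reflection in $x_1$. For $\mu>1$, put $W_\mu=\rho^{2\mu}q^{-\delta}$ and
\[
\|u\|_{\XX_\mu}=\sup\Big(\frac{|u^\ev|_2}{W_\mu}+\frac{|u^\od|_2}{qW_\mu}\Big),\qquad
\|f\|_{\YY_\mu}=\sup r^2\Big(\frac{|f^\ev|_0}{W_\mu}+\frac{|f^\od|_0}{qW_\mu}\Big).
\]
We call the expression under the second supremum the \emph{relative size} of $f$. The following observation is used several times.

\smallskip
\noindent(S) \emph{If the relative size of $f$ is at most $C\rho^\epsilon$ for some $\epsilon>0$, and is $o(1)$ on $\{r\ge r_1\}$ for each $r_1>0$, then $\|f\|_{\YY_\mu}=o(1)$.}
\smallskip

We need two values of $\mu$, namely
\[
K_0=1+2\delta\qquad\text{and}\qquad K=\beta+1+\delta .
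\]
For both, $m=2\mu+\delta$ is not an integer. For a function $c(t)$, put $\|c\|=\sup s^{2-K}(|c|+s^2|\dot c|)$. Treating separately the cases $|t-t'|\le\max(s,s')^2$ and $|t-t'|>\max(s,s')^2$, we find
\[
|c(t)-c(t')|\le C\|c\|\max(s,s')^{K-2-\delta}|t-t'|^{\delta/2}.
\]
Therefore, as a function on $\M$,
\begin{equation}\label{eq:c}
|c|_0\le C\|c\|\rho^{2K-4}q^\delta,\qquad\text{and}\qquad |c|_0=o(1)\|c\|\ \text{ on each }\{r\ge r_1\}.
\end{equation}
Let $Z_*=\chi(r/2r_0)Z(p)$. By \eqref{eq:c}, $\|cZ_*\|_{\YY_K}\le C\|c\|$.

We call a family $F$ on $\M$ \emph{admissible} if it is $G$-equivariant, has scale $r$ with the charts of $\tilde F$, is smooth up to $t=0$ on each set $\{r\ge r_1\}$, and satisfies $[F-F_\Cat]\le C\rho^\delta$ for $r\le4r_0$. The family $\tilde F$ is admissible.

\begin{prop}\label{prop:patch}
Let $F$ be admissible and let $t_0$ be small. There is a linear map $f\mapsto(u,c)$ with
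\[
P_Fu+cZ_*=f,\qquad \|u\|_{\XX_K}+\|c\|\le C\|f\|_{\YY_K}.
\]
On even functions, $P_F:\XX_{K_0}\to\YY_{K_0}$ has a right inverse of norm at most $C$.
\end{prop}

\begin{proof}
Let $\mu$ be $K$ or $K_0$, and let $\|f\|_{\YY_\mu}=1$. It suffices to construct, linearly in $f$ and with uniform bounds, a solution up to an error of norm at most $1/2$. A Neumann series then removes the error. Every operation below preserves the symmetries and the parity in $x_1$.

\emph{Step 1: the interior region.} Let $\chi_\epsilon=\chi(r/(\epsilon\sqrt s))$ with $0<\epsilon<1/4$, and let $\tau=1/s$. For $r\le\sqrt s$, the local norms in the coordinates $(p,\tau)$ are equivalent to those on $\M$, and $W_\mu$ is comparable to $s^\mu\bar r^{-\delta}$. Extend $s^{2-\mu}\chi_\epsilon f$ to $\tau<1/t_0$ as a function constant in $\tau$. Its even part is bounded in $Y_{-\delta}$, and its odd part is bounded in $Y_{1-\delta}$. Lemma \ref{lem:interior}, applied to each part, gives $U$ with $\TT U=s^{2-\mu}\chi_\epsilon f$. Put
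\[
u_{\rm int}=\chi_{2\epsilon}s^\mu U,\qquad c=s^{\mu-2}\Lambda(U).
\]
Both are bounded in the required norms, and $c=0$ if $f$ is even. We have
\[
P_Fu_{\rm int}+cZ_*=\chi_\epsilon f+e+e',
\]
where
\begin{align*}
e&=\chi_{2\epsilon}\big(P_F(s^\mu U)-s^{\mu-2}(\p_\tau-J)U\big),\\
e'&=[P_F,\chi_{2\epsilon}](s^\mu U)+(1-\chi_{2\epsilon})cZ_* .
\end{align*}
By \eqref{eq:Pcat} and \eqref{eq:p3}, the relative size of $e$ is at most $C(r^2/s+\rho^\delta)\le C\epsilon^2+o(1)$, with $C$ independent of $\epsilon$. We fix $\epsilon$ so that $\|e\|\le1/8$ for small $t_0$. It remains to solve for $f'=(1-\chi_\epsilon)f-e'$, which has bounded norm and is supported in $\{r\ge\epsilon\sqrt s\}$.

\emph{Step 2: the exterior region.} Observe that
\[
W_\mu=\rho^m(\rho/r)^\delta,\qquad qW_\mu=\rho^{m-1}(r/\rho)^{1-\delta}.
\]
On the support of $f'$, the scales $r$ and $\rho$ are comparable. On each sheet we regard $\chi(r/r_0)f'$ as a function on $\R^n\times I$. We apply Lemma \ref{lem:exterior} with exponent $m$ to its even part and with exponent $m-1$ to its odd part, and call the sum of the solutions $v$. Since $v^\od$ vanishes at $x=0$, we have, at scale $r$,
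\[
|v^\ev|_2\le C\rho^m=C(r/\rho)^\delta W_\mu,\qquad
|v^\od|_2\le Cr\rho^{m-2}=C(r/\rho)^\delta qW_\mu .
\]
Put $u_{\rm ext}=\chi(r/2r_0)(1-\chi(r/Rs))v$ and $f''=f'-P_Fu_{\rm ext}$.

For $Rs\le r\le r_0$, each sheet of $F$ differs from the static hyperplane by a field $V$ with $[V]\le C(q^{-1}+\rho^\delta)$. Where $r\le2Rs$ or $r\ge r_0$, the quantity $q^{-1}+\rho^\delta$ is bounded below. So by \eqref{eq:p3}, the relative size of $f''$ is everywhere at most
\[
C(q^{-1}+\rho^\delta)(r/\rho)^\delta\le C\rho^\delta .
\]
Here we used $q^{-1}\le Cq^{-\delta}$ and $q^{-\delta}(r/\rho)^\delta=\rho^\delta$.

\emph{Step 3: away from the origin.} Fix $r_1<r_0$ so that $\|\chi(r/r_1)f''\|\le1/8$ for small $t_0$. On $\{r\ge r_1/8\}$ the family $F$ is smooth up to $t=0$. There we solve $P_Fw=(1-\chi(r/r_1))f''$ with zero initial and boundary values. The right side vanishes near the boundary, so Schauder estimates bound $w$ in $C^{2+\delta,1+\delta/2}$ independently of $t_0$. Since $|w|\le Ct_0$, interpolation gives $|w|_0+|\nabla w|_0=o(1)$. Hence $u_{\rm far}=(1-\chi(4r/r_1))w$ solves the same equation up to an error of norm $o(1)$. The pair $(u_{\rm int}+u_{\rm ext}+u_{\rm far},\,c)$ has error at most $1/4+o(1)$, as required.
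\end{proof}

\subsection{The exact solution and its displacement}

Put
\[
\omega=W_{K_0}/r=\rho^{4\delta}q^{-1-\delta}.
\]
By \eqref{eq:q}, $\rho^2\le C\omega\le C$.

\begin{prop}\label{prop:one}
There is an admissible family $F$ with $E(F)=0$ and $[F-\tilde F]\le C\omega$, all of whose rescaled derivatives are bounded.
\end{prop}

\begin{proof}
By \eqref{eq:err1}, the relative size of the even function $E(\tilde F)$ in $\YY_{K_0}$ is at most $C\rho^{1/3-4\delta}$. On $\{r\ge r_1\}$, the family $\tilde F$ differs from an exact solution by $s^2$ times a smooth field. So $\|E(\tilde F)\|_{\YY_{K_0}}=o(1)$ by (S).

Let $\tilde\nu$ be the normal of $\tilde F$. For even $u$ we have $[u\tilde\nu]\le C\omega\|u\|_{\XX_{K_0}}$. Since $\omega$ is bounded, \eqref{eq:p4} gives
\[
\|Q_{\tilde F}(u\tilde\nu)-Q_{\tilde F}(u'\tilde\nu)\|_{\YY_{K_0}}\le C(\|u\|+\|u'\|)\|u-u'\|
\]
for small even $u,u'$. Let $\mathcal R$ be the right inverse from Proposition \ref{prop:patch}. For small $t_0$, the map $u\mapsto-\mathcal R(E(\tilde F)+Q_{\tilde F}(u\tilde\nu))$ is a contraction on a ball of radius $o(1)$. Its fixed point $u_0$ gives $F=\tilde F+u_0\tilde\nu$ with $E(F)=0$.

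In the rescaled charts, $u_0$ solves a quasilinear parabolic equation with uniformly smooth coefficients. Interior regularity bounds all its derivatives once we discard the first half of the time interval. Finally $[F-F_\Cat]\le C(r+\omega)$ for $r\le 4r_0$, so $F$ is admissible.
\end{proof}

We fix such a flow $F=\tilde F+u_0\tilde\nu$, with $\|u_0\|_{\XX_{K_0}}$ small and with normal $\nu$. From now on constants may depend on $F$, and decreasing $t_0$ means restricting $F$. Define
\[
\zeta=-k_1\,s\,\chi(r/2r_0)\,\Phi(p),\qquad X=e_1-\zeta\nu,\qquad \hat Z=X\cdot\nu .
\]
By Lemma \ref{lem:cat}, $s\Phi=x_1+O(\rho^2)$. Hence $\zeta=O(r)$ and $X=e_1+O(r)$. The field $X$ translates the neck and is almost tangent to the sheets. The following lemma is the rigorous form of \eqref{eq:formal}.

\begin{lemma}\label{lem:mode}
The function $\hat Z$ is odd, and
\[
|\hat Z-Z_*|_0+|sP_F\hat Z-\beta Z_*|_0\le C\omega .
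\]
\end{lemma}

\begin{proof}
Oddness is clear. For $r\ge r_0$ the estimate only asserts boundedness, so let $r\le r_0$. We first claim that
\[
\tilde\nu\cdot e_1=Z-k_1x_1+O(\rho^2).
\]
For $r\le2Rs$ this follows from $\tilde F-F_\Cat=O(r^2)$ and $r\le C\rho^2$. For $r\ge Rs$, the gradient of the upper graph in \eqref{eq:graphs} is $w+\nabla h$. Here $w=O(q^{-2})$ is the gradient of the catenoid, $\nabla h=O(r)$, and $\p_1h=k_1x_1+O(\rho^2)$. The differential of $w\mapsto-w_1(1+|w|^2)^{-1/2}$ is $-e_1$ up to quadratic terms. Thus
\[
\tilde\nu\cdot e_1=Z-\p_1h+O\big(r(q^{-4}+r^2)\big),
\]
and the claim follows because $r/q=\rho^2$. Now $|\nu-\tilde\nu|_0\le C\omega$ and $\zeta=-k_1x_1+O(\rho^2)$. Together these give the bound for $\hat Z-Z$.

By \eqref{eq:exact}, $P_F\hat Z=-P_F\zeta=k_1P_F(s\Phi)$. By \eqref{eq:Pcat} and Lemma \ref{lem:cat},
\[
P_{F_\Cat}(s\Phi)=\frac ns Z+p^T\cdot\nabla\Phi-\Phi=\frac nsZ+O(1).
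\]
By \eqref{eq:p3}, $|(P_F-P_{F_\Cat})(s\Phi)|_0\le C(r+\omega)/r$. We multiply by $k_1s=O(\rho^2)$ and use $nk_1=\beta$. This gives $|sP_F\hat Z-\beta Z|_0\le C(\rho^2+\omega/q)\le C\omega$.
\end{proof}

For any function $a(t)$, \eqref{eq:exact} gives
\begin{equation}\label{eq:LaX}
L_F(aX)=\Big(\dot a+\frac\beta sa\Big)Z_*+\dot a\,(\hat Z-Z_*)+\frac as\,(sP_F\hat Z-\beta Z_*).
\end{equation}
Put $\|a\|_*=\|a/s\|+\|\dot a\|$, so that $|a|\le\|a\|_*s^{K-1}=\|a\|_*s^\delta\alpha$. From here on we use only the exponent $K$, and we write $W=W_K$. Note that
\begin{equation}\label{eq:W}
qW/r^2=\rho^{2K-4}q^{-1-\delta}.
\end{equation}

\begin{prop}\label{prop:inverse}
For small $t_0$, there is a linear map $f\mapsto(u,a)$ with
\[
L_F(u\nu+aX)=f,\qquad \|u\|_{\XX_K}+\|a\|_*\le C\|f\|_{\YY_K}.
\]
\end{prop}

\begin{proof}
Let $\|f\|_{\YY_K}=1$, take $(u,c)$ from Proposition \ref{prop:patch}, and set
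\[
a=-s^\beta\int_0^s\sigma^{-\beta}c(-\sigma)\,d\sigma .
\]
Then $\dot a+\beta a/s=c$. Since $K-1>\beta$, the integral converges and $\|a\|_*\le C$. The error $L_F(u\nu+aX)-f$ consists of the last two terms of \eqref{eq:LaX}, which are odd. By \eqref{eq:c}, \eqref{eq:W} and Lemma \ref{lem:mode}, their relative size is at most $C\rho^{4\delta}q^\delta\le C\rho^{3\delta}$, and it is $o(1)$ on each $\{r\ge r_1\}$. By (S) the error has norm $o(1)$, and a Neumann series removes it.
\end{proof}

We next estimate the quadratic terms. Call a vector field $V$ \emph{controlled} if
\[
\langle V\rangle\le C\rho^{2\beta}\qquad\text{and}\qquad[V]\le Cr\rho^{2\beta-2}.
\]
The field $\alpha X$ is controlled, because $[X]\le C$ and $|s^\gamma|_0\le C\rho^{2\gamma}$ for $\gamma\ge\delta/2$. Moreover $[\alpha X]=o(1)$ on each $\{r\ge r_1\}$. If $\|a\|_*\le1$, then $aX$ is controlled, by \eqref{eq:c} and \eqref{eq:q}. Any field with $|V|_2\le CqW$ is controlled, because $qW/r=\rho^{2\beta+2\delta}q^{-\delta}$. For two controlled fields, \eqref{eq:q} gives
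\begin{equation}\label{eq:bilinear}
r\{V,U\}\le Cr^2\rho^{4\beta-2}=C\rho^{2\beta-2\delta}q^{2+\delta}\,W\le C\rho^{2\beta-2-3\delta}\,W .
\end{equation}
The last exponent is positive by \eqref{eq:delta}. This bound is in terms of the even weight $W$, so it can be used without regard to parity.

\begin{lemma}\label{lem:displaced}
We have $\|E(F\pm\alpha X)\|_{\YY_K}=o(1)$.
\end{lemma}

\begin{proof}
For $a=\alpha$ the first term of \eqref{eq:LaX} vanishes. So $L_F(\alpha X)$ is odd and $|L_F(\alpha X)|_0\le C\rho^{2\beta-2}\omega$. By \eqref{eq:W}, its relative size is at most $C\rho^{2\delta}$. By \eqref{eq:p4} and \eqref{eq:bilinear}, the relative size of $Q_F(\pm\alpha X)$ is at most $C\rho^{2\beta-2-3\delta}$. Both are $o(1)$ on each $\{r\ge r_1\}$, and (S) applies.
\end{proof}

\section{Inserting the small neck}\label{sec:two}

\subsection{The approximate solution}

Let $y=(x_2,\dots,x_n,z)$ and $d=|y|$. The dilations $F/s$ converge smoothly to $\Cat$ on compact sets. So for a small fixed $\epsilon_1>0$, the part of $F$ near $sbe_1$ is a graph $x_1=g(y,t)$ over $\{d\le4\epsilon_1s\}$, contained in $\{r<\frac32bs\}$. The function $g$ is even in each coordinate of $y$, and $g=O(s)$ at scale $s$. Since $\nabla g(0,t)=0$, at scale $d$ we have
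\begin{equation}\label{eq:g}
[g\,e_1]\le Cd/s .
\end{equation}

Take two copies $\M_\pm$ of $\M$, remove the set $\{d<b\alpha\}$ from this graph in each, and identify the two boundaries. We call the resulting spacetime $\hat\M$, and we let $\D\subset\hat\M$ be the union of the two annuli $\{b\alpha\le d\le4\epsilon_1s\}$. Put $\eta=1-\chi(d/R\alpha)$ on $\D$ and $\eta=1$ elsewhere. On $\M_\pm$ define
\[
\hat F=F\pm\alpha\,(e_1-\eta\zeta\nu)\mp\alpha\,\chi\Big(\frac d{\epsilon_1s}\Big)\big(1-\psi(d/\alpha)\big)e_1 ,
\]
where the last term is zero outside $\D$. Outside $\D$ we thus have $\hat F=F\pm\alpha X$.

Inside $\D$ there are two useful descriptions, both at scale $d$. For $d\le\epsilon_1s$,
\[
\hat F=F_{\Cat'}+g\,e_1\mp\alpha\eta\zeta\nu,\qquad\text{where}\quad F_{\Cat'}=(\pm\alpha\psi(d/\alpha),\,y)
\]
parametrizes $\alpha\Cat'$. We give $\hat\M$ the smooth structure of $\alpha\Cat'$ near $d=b\alpha$. Since $\zeta=O(s)$ on $\D$, \eqref{eq:g} gives
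\begin{equation}\label{eq:near}
[\hat F-F_{\Cat'}]\le C\Big(\frac ds+\frac{\alpha s}d\Big)\qquad(d\le\epsilon_1s).
\end{equation}
On the other hand,
\begin{equation}\label{eq:far}
[\hat F-(F\pm\alpha X)]\le C(\alpha/d)^{n-1},\qquad[\alpha X]\le C\alpha\qquad(d\ge2R\alpha).
\end{equation}
Let $d_*=\alpha(s/\alpha)^{1/n}$. The right side of \eqref{eq:near} is $o(1)$ for $d\le d_*$, and those of \eqref{eq:far} are $o(1)$ for $d\ge d_*$. So for small $t_0$, $\hat F$ is a $G'$-equivariant family of immersions, with scale $\ell=d$ on $\D$ and $\ell=r$ elsewhere. Its time slices are standard connected sums of four spheres, so they are diffeomorphic to $S^n$.

Away from the small neck, the normal $\hat\nu$ of $\hat F$ is close to $\nu$ on one copy and to $-\nu$ on the other. Reversing the normal changes the signs of $E$ and $L$ and leaves $P$ unchanged. Hence Proposition \ref{prop:inverse} and Lemma \ref{lem:displaced} hold for either normal, with the same field $X$. On each copy we apply them with the normal that is close to $\hat\nu$.

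Define $\kappa$ by $\kappa(\beta-1)=1+\delta/2$. By \eqref{eq:delta}, $0<\kappa<n-2$. On $\D$ we use the weight
\[
\hat W=s^K(s/d)^\kappa=s^{\delta/2}\,\alpha\,(\alpha/d)^\kappa .
\]
It is comparable to $W$ on $\p\D$, and it is much smaller than $\alpha$ on the small neck. For $G'$-invariant functions on $\hat\M$, put
\[
\|u\|_{\hat\XX}=\sup_{\D}\frac{|u|_2}{\hat W}+\sup_{\hat\M\setminus\D}\frac{|u|_2}{qW}+\sup_{\{r\ge Rs\}}\frac{|u^\ev|_2}{W}.
\]
Here the even part is taken within each copy $\M_\pm$. We define $\|f\|_{\hat\YY}$ in the same way, with $\ell^2|f|_0$ in place of $|u|_2$.

\begin{lemma}\label{lem:err2}
We have $\|E(\hat F)\|_{\hat\YY}=o(1)$.
\end{lemma}

\begin{proof}
Outside $\D$ this is Lemma \ref{lem:displaced}. Put $\Omega=s^{-\delta/2}(\alpha/s)^{(n-2-\kappa)/n}$. This is the power of $s$ with exponent
\[
\frac1n\Big((n-2)(\beta-1)-1-\frac{n+1}2\delta\Big),
\]
which is positive by \eqref{eq:delta}.

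In $\D\cap\{d\ge d_*\}$, Lemma \ref{lem:displaced}, \eqref{eq:far} and \eqref{eq:p1} give $|E(\hat F)|_0\le o(1)s^{K-2}+C\alpha^{n-1}d^{-n}$. Therefore
\[
d^2|E(\hat F)|_0/\hat W\le o(1)+Cs^{-\delta/2}(\alpha/d)^{n-2-\kappa}\le o(1)+C\Omega .
\]
In $\{d\le d_*\}$ we have $E(F_{\Cat'})=O(\alpha/s)$. So \eqref{eq:near} and \eqref{eq:p1} give $d^2|E(\hat F)|_0\le C(d^2/s+\alpha s)$. Therefore
\begin{align*}
d^2|E(\hat F)|_0/\hat W&\le Cs^{-\delta/2}\Big(\frac\alpha s\Big(\frac d\alpha\Big)^{2+\kappa}+s\Big(\frac d\alpha\Big)^\kappa\Big)\\
&\le C\Omega+Cs^{1-\delta/2-(1+\delta/2)/n}.
\end{align*}
All these bounds are $o(1)$.
\end{proof}

\subsection{The linearized equation}

Our unknowns are triples $\mathbf u=(u,a_+,a_-)$, with norm $\|\mathbf u\|=\|u\|_{\hat\XX}+\|a_+\|_*+\|a_-\|_*$. They form a Banach space. Each triple determines the vector field
\[
V_{\mathbf u}=u\hat\nu+\eta\,a_\pm X\qquad\text{on }\M_\pm .
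\]

\begin{prop}\label{prop:inverse2}
For small $t_0$, there is a linear map $\hat{\mathcal R}:f\mapsto\mathbf u$ with $L_{\hat F}V_{\mathbf u}=f$ and $\|\mathbf u\|\le C\|f\|_{\hat\YY}$.
\end{prop}

\begin{proof}
Let $\|f\|_{\hat\YY}=1$. As before, it suffices to solve the equation up to an error of norm at most $1/2$.

\emph{Step 1: the small neck.} Let $\chi_\epsilon=\chi(d/\epsilon s)$ on $\D$, extended by zero, with $4\epsilon\le\epsilon_1$. Use the coordinates $F_{\Cat'}/\alpha\in\Cat'$ and $\tau$, where $d\tau=\alpha^{-2}dt$. The function $s^{-\delta/2}\alpha\chi_\epsilon f$, extended to earlier times as a function constant in $\tau$, is bounded in $Y_{-\kappa}$. By $G'$-invariance, it is even in all $n$ coordinates perpendicular to the axis of $\Cat'$. Lemma \ref{lem:interior}(i) gives $U$, bounded in $X_{-\kappa}$, with
\[
(\p_\tau-J)U=s^{-\delta/2}\alpha\chi_\epsilon f .
\]
Put $u_{\rm int}=\chi_{2\epsilon}s^{\delta/2}\alpha U$. Then $P_{\hat F}u_{\rm int}=\chi_\epsilon f+e+e'$, where $e'$ is the commutator with the cutoff and $e$ collects the remaining terms.

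Relative to $\hat W/d^2$, the time dependence of the rescaling and of the factor $s^{\delta/2}\alpha$ contributes at most $Cd^2/s$ to $e$. By \eqref{eq:near} and \eqref{eq:p3}, the difference $P_{\hat F}-P_{F_{\Cat'}}$ contributes at most $C(\epsilon+s)$. We fix $\epsilon$ so that $\|e\|_{\hat\YY}\le1/4$ for small $t_0$. The remainder $f'=(1-\chi_\epsilon)f-e'$ vanishes on $\D\cap\{d\le\epsilon s\}$. It therefore defines two functions $f'_\pm$ on $\M$ with $\|f'_\pm\|_{\YY_K}\le C$.

\emph{Step 2: the two copies.} By Proposition \ref{prop:inverse}, we can solve $L_F(u_\pm\nu+a_\pm X)=f'_\pm$. Put $u=u_{\rm int}+\eta u_\pm$ on $\M_\pm$. Then $\mathbf u=(u,a_+,a_-)$ has bounded norm. Since $\eta f'=f'$, we have $L_{\hat F}V_{\mathbf u}=f+e+e''$, where
\[
e''=\big(P_{\hat F}(\eta u_\pm)-\eta P_Fu_\pm\big)+\big(L_{\hat F}(\eta a_\pm X)-\eta L_F(a_\pm X)\big).
\]
We estimate $e''$ in three regions. On $\D$ we have $|u_\pm|_2\le Cs^K$ and $|a_\pm X|_2+[a_\pm X]\le Cs^{K-1}$.

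For $d\le3R\alpha$, we estimate the terms separately. This gives
\[
d^2|e''|_0\le Cs^{K-1}=Cs^\delta\alpha\le Cs^{\delta/2}\hat W .
\]
On the rest of $\D$ we have $\eta=1$. There \eqref{eq:far}, \eqref{eq:p2} and \eqref{eq:p3} give
\[
d^2|e''|_0\le C\big(\alpha+(\alpha/d)^{n-1}\big)(s^K+d\,s^{K-1})\le C\big(\alpha+(\alpha/s)^\kappa\big)\hat W .
\]
Outside $\D$, the estimates \eqref{eq:p2}, \eqref{eq:p3}, \eqref{eq:q} and \eqref{eq:bilinear} give
\[
r^2|e''|_0\le C[\alpha X]\,qW+Cr\{\alpha X,a_\pm X\}\le C\rho^{2\beta-2-3\delta}W .
\]
The middle expression is also $o(1)$ on each $\{r\ge r_1\}$, so (S) applies. Thus $\|e''\|_{\hat\YY}=o(1)$, and the total error is at most $1/4+o(1)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first record the estimate for the nonlinear terms.

\begin{lemma}\label{lem:Q}
On $\D$ we have
\begin{equation}\label{eq:VD}
[V_{\mathbf u}]+\alpha^{-1}|V_{\mathbf u}|\le Cs^{\delta/2}\|\mathbf u\| .
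\end{equation}
Everywhere on $\hat\M$ we have $[V_{\mathbf u}]\le C\|\mathbf u\|$. For $\mathbf u,\mathbf u'$ of small norm,
\[
\|Q_{\hat F}(V_{\mathbf u})-Q_{\hat F}(V_{\mathbf u'})\|_{\hat\YY}\le C(\|\mathbf u\|+\|\mathbf u'\|)\|\mathbf u-\mathbf u'\| .
\]
\end{lemma}

\begin{proof}
Let $\|\mathbf u\|=1$. On $\D$ we have $[u\hat\nu]\le C\hat W/d$. The quantity $[\eta a_\pm X]$ is at most $Cs^{K-1}/\alpha=Cs^\delta$ for $d\le3R\alpha$, and at most $Cs^{K-1}$ on the rest of $\D$. In both cases it is at most $C\hat W/d$. Hence
\[
[V_{\mathbf u}]\le C\hat W/d\le Cs^{\delta/2}\qquad\text{on }\D .
\]
Also $|V_{\mathbf u}|\le C(\hat W+s^{K-1})\le Cs^{\delta/2}\alpha$ there, which proves \eqref{eq:VD}. Outside $\D$, the field $V_{\mathbf u}$ is controlled.

For two triples of norm one, it follows that $d\{V_{\mathbf u},V_{\mathbf u'}\}\le C\hat W$ on $\D$. By \eqref{eq:bilinear}, $r\{V_{\mathbf u},V_{\mathbf u'}\}\le CW$ outside $\D$. The last claim now follows from \eqref{eq:p4}.
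\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:err2}, Proposition \ref{prop:inverse2} and Lemma \ref{lem:Q}, for small $t_0$ the map
\[
\mathbf u\mapsto-\hat{\mathcal R}\big(E(\hat F)+Q_{\hat F}(V_{\mathbf u})\big)
\]
is a contraction on a ball of radius $o(1)$. Fix such a $t_0$, and let $\mathbf u$ be the fixed point. Then $\hat F+V_{\mathbf u}$ is a $C^{2+\delta,1+\delta/2}$ family of immersed spheres with zero error. Locally it is a graphical solution of MCF, so it is smooth as a family of hypersurfaces for $t>-t_0$. We reparametrize it along normal trajectories, starting at $t=-t_0/2$. This gives a smooth solution $M_t$ of \eqref{eq:mcf}, and after a shift of time $s=T-t$. Since $[V_{\mathbf u}]$ is small,
\begin{equation}\label{eq:Abound}
|A|\le C/\ell\qquad\text{everywhere.}
\end{equation}

Where $r$ is small, the distance of an image point from the origin is comparable to $r$. The other image points stay away from the origin, because $\Sigma_t$ is embedded and our perturbations are small. So by \eqref{eq:Abound}, the origin is the only possible singular point. By \eqref{eq:Abound} and interior estimates, it is enough to prove the convergence statements in $C^2$.

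Put $\xi(t)=g(0,t)e_1$, so that $\xi(t)/s\to be_1$. Fix $L>b$. By \eqref{eq:g}, \eqref{eq:near} and \eqref{eq:VD},
\[
\alpha^{-1}\big(\hat F+V_{\mathbf u}-\xi-F_{\Cat'}\big)\to0\qquad\text{in }C^2\text{ on }\{d\le L\alpha\}
\]
as $s\to0$, in the coordinates of $\Cat'$. On all of $\D$, the last $n$ coordinates of the image differ from $y$ by $o(\alpha)$. The image of the complement of $\D$ stays at distance at least $s/C$ from $\xi$. Hence no other part of $M_t$ contributes to the limit, and (2) follows.

Outside $\{d\le L\alpha\}$, \eqref{eq:Abound} gives $\alpha|A|\le C/L+C\alpha/s$. Taking $L$ large and using (2), we obtain
\[
\lim_{s\to0}\alpha\max_{M_t}|A|=\max_{\Cat'}|A|=\sqrt{n(n-1)}/b .
\]
Since $\alpha=(T-t)^\beta$, this is (1).

On $\{r\le L\sqrt s\}$, with the part $\{d\le s/L\}$ of $\D$ removed, each of the two copies differs from $F_\Cat$ by a field $V$ with $|V|_2/r\to0$ as $s\to0$. The removed part lies within distance $Cs/L$ of $\xi$. Now $s^{-1}F_\Cat$ parametrizes $\Cat$, and $s^{-1/2}F_\Cat$ converges to $\{z=0\}$ with multiplicity two, smoothly away from the origin. This proves (3).

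Finally, at $t=0$ the functions $\alpha$ and $a_\pm$ vanish, and so does the catenoidal term in \eqref{eq:graphs}. Near the origin, each of the four sheets is then obtained from a graph $z=\pm h(x,0)$ by the displacements $u_0\tilde\nu$ and $u\hat\nu$. At that time $\rho=r$ and $q=1/r$, so
\[
|u_0|_2+|u|_2\le C\big(r^{2K_0+\delta}+r^{2K+\delta-1}\big)\le Cr^{2+5\delta}.
\]
Together with Lemma \ref{lem:sigma}, this gives (4) and completes the proof.
\end{proof}

\end{document}
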